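\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbq}{\mathbb{Q}}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbc}{\mathbb{C}}
\newcommand{\bbk}{\mathbb{K}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\hh}{\hat{h}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rmk}[theorem]{Remark}

\begin{document}

\title[Sharp Sum-Product Inequalities on Elliptic Curves]
{Sharp Sum-Product Inequalities for $x$-Coordinates of Points on Elliptic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}


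\begin{abstract}
We prove a sharp form of the incompatibility between the group law on an elliptic curve and the addition of $x$-coordinates. Let $\cP$ be any set of $n\geq 2$ non-zero points on an elliptic curve over $\bbc$. We show that
\[|\cP+\cP|\cdot|x(\cP)+x(\cP)|\geq n^3\exp(-C\sqrt{\log n})\]
with an absolute constant $C$. When $\cP=-\cP$, the same bound holds with the product set of $x(\cP)$ in place of its sumset. The exponent $3$ is best possible, and there is no dependence on the curve, the field of definition, or the rank. The proof combines a gap principle for chords, the positivity of N\'eron functions, and an entropy estimate in the Mordell-Weil lattice. As an application, we obtain the sum-product exponent $3/2$ for elliptic curves.
\end{abstract}

\maketitle

\section{Introduction}\label{Introduction}

Points on an elliptic curve can be added in two unrelated ways. One may use the chord and tangent law, or one may add their $x$-coordinates as numbers. A finite set that is well adapted to one of these operations is expected to be badly adapted to the other. This is the elliptic counterpart of the sum-product problem of Erd\H{o}s and Szemer\'edi \cite{ES83}.

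To fix notation, let $E/\bbc$ be an elliptic curve given by a Weierstrass equation, and let $\cP\subseteq E(\bbc)\setminus\{O\}$ be a set of $n$ points. Put $S=x(\cP)$, so that $n/2\leq|S|\leq n$. We write $\cP+\cP$ for the sumset of $\cP$ in $E(\bbc)$, and $S+S$ and $S\cdot S$ for the sumset and the product set of $S$ in $\bbc$.

The first results of this kind measure the structure of $\cP$ by a rank. Bremner \cite{Bre99} predicted that a long arithmetic progression of $x$-coordinates forces the Mordell-Weil rank to be large, and this was confirmed by Garc\'ia-Fritz and Past\'en \cite{GP21,GP26}. Choi \cite{Cho25} replaced progressions by sets with $|S+S|\leq K|S|$ and proved that $n\leq A(E,K)^r$ when $\cP\subseteq E(\bbq)$ and $E(\bbq)$ has rank $r\geq1$. Harrison, Mudgal, and Schmidt \cite{HMS26} deduced from the uniform Mordell-Lang theorem that
\begin{equation}\label{rank_bound}
|S+S|\geq c^{1+r}n^2
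\end{equation}
whenever $\cP$ lies in a subgroup of rank $r$, where $c>0$ is absolute. For abelian varieties, see \cite{Cho26}. Bounds of this shape carry no information once $r$ exceeds a constant multiple of $\log n$.

For arbitrary sets, the natural measure is $|\cP+\cP|$. Bays and Breuillard \cite{BB21} showed that
\begin{equation}\label{max_bound}
\max\{|\cP+\cP|,|S+S|\}\gg n^{1+\delta}
\end{equation}
for some $\delta>0$, and Chernikov, Peterzil, and Starchenko \cite{CPS24} obtained $\delta=1/21$; see the account in \cite[\S2.2]{HMS26}. Using the weak polynomial Freiman-Ruzsa theorem, it is also shown in \cite{HMS26} that
\begin{equation}\label{asymmetric_bound}
|\cP+\cP|\leq Kn\quad\Longrightarrow\quad|S+S|\gg n^2/K^{D}
\end{equation}
for a large constant $D$. The results \eqref{rank_bound}--\eqref{asymmetric_bound} hold for general correspondences between one-dimensional groups, and so apply to $S\cdot S$ as well.

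In this paper we find the optimal exponent in the inequality between the two sumsets.

\begin{theorem}\label{main_theorem}
There is an absolute constant $C>0$ with the following property. Let $E/\bbc$ be an elliptic curve given by a Weierstrass equation, and let $\cP\subseteq E(\bbc)\setminus\{O\}$ be a set of $n\geq2$ points. Then
\[|\cP+\cP|\cdot|x(\cP)+x(\cP)|\geq n^3\exp\bigl(-C\sqrt{\log n}\bigr).\]
\end{theorem}

The same argument treats the multiplicative group, provided that $\cP$ is the full preimage of its set of $x$-coordinates.

\begin{theorem}\label{main_theorem_product}
In the setting of Theorem~\ref{main_theorem}, suppose in addition that $\cP=-\cP$. Then
\[|\cP+\cP|\cdot|x(\cP)\cdot x(\cP)|\geq n^3\exp\bigl(-C\sqrt{\log n}\bigr).\]
\end{theorem}

On every curve, the exponent $3$ is attained in two opposite ways. The left-hand sides are $O(n^3)$ when $\cP$ consists of consecutive multiples of a point. They are also $O(n^3)$ when $x(\cP)$ is an arithmetic, respectively geometric, progression. For comparison, the incidence argument of Elekes \cite{Ele97}, which is the classical route to inequalities of this shape, produces the exponent $5/2$.

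Two consequences are immediate. In both, $o(1)$ tends to $0$ as $n\to\infty$, uniformly in $E$ and $\cP$.

\begin{corollary}\label{three_halves}
We have $\max\{|\cP+\cP|,|S+S|\}\geq n^{3/2-o(1)}$. If $\cP=-\cP$, then also $\max\{|\cP+\cP|,|S\cdot S|\}\geq n^{3/2-o(1)}$.
\end{corollary}

\begin{corollary}\label{few_many}
If one of the sets $\cP+\cP$ and $S+S$ has at most $Kn$ elements, then the other has at least $n^{2-o(1)}/K$ elements.
\end{corollary}

Thus \eqref{max_bound} holds for every $\delta<1/2$. Up to a factor $n^{o(1)}$, the implication \eqref{asymmetric_bound} holds with $D=1$, which is the least possible value, and it remains true with the two groups interchanged. The interchanged statement concerns the sets studied in \cite{Cho25}. It is excluded in \cite{HMS26}, since the additive group has no Mordell-Lang theorem.

\begin{rmk}
The theorems do not supersede \eqref{rank_bound}, which is stronger for sets of small rank. We also do not decide whether the exponent $3/2$ in Corollary~\ref{three_halves} can be raised to $2$.
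\end{rmk}

We now outline the proof of Theorem~\ref{main_theorem}. By specialization, the points may be taken to be algebraic. Choose $a,b\in\cP$ at random, and then choose $c,d\in\cP$ at random subject to $x(a)+x(b)=x(c)+x(d)$. If the theorem fails, the data $(a+b,c)$ leave many possibilities for $a$. Let $a,a'$ be two of them. The slope $\ell$ of the chord through $a$ and $b$ satisfies
\[\ell^2=x(a+b)+x(c)+x(d),\]
so that $x(d)$ is obtained from $a$ through two successive double covers. Each cover gives a positivity inequality at every place. Adding these inequalities shows that, on average, $\hh(a-a')$ is at least $\hh(a)$ up to a small error. On the other hand, Euclidean geometry shows that the average of $\hh(a-a')$ is at most that of $\hh(a)$ as soon as $a+b$ is known. An entropy argument breaks the tie: one further bit of information, suitably chosen, lowers the upper bound by more than the error.

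The lower bound is a gap principle in the tradition of Mumford \cite{Mum65} and Helfgott and Venkatesh \cite{HV06}. Such principles were applied to additive patterns of $x$-coordinates in \cite{Cho25}. The positivity and smoothing of N\'eron functions go back to Elkies (see \cite[Chapter~VI]{Lan88}) and to Hindry and Silverman \cite{HS88}; see also \cite{BP05}. Conditionally independent copies are a standard device in the entropy theory of sumsets \cite{Tao10}. The one deep result that we quote is the uniform Bogomolov theorem of Gao, Ge, and K\"uhne \cite{GGK21}, which disposes of points of very small height.

Section~\ref{Geometry} proves the upper bound for $\hh(a-a')$, and Section~\ref{Gap_principles} proves the lower bound. Section~\ref{Extraction} extracts a large subset whose points have comparable heights. Section~\ref{Proof} completes the proofs of the two theorems, and Section~\ref{Applications} gives applications. Constants implied by $O(\cdot)$ and $\ll$ are absolute throughout.

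\section{The Geometry of Sums in the Mordell-Weil Lattice}\label{Geometry}

\subsection{Mordell-Weil geometry}

Let $E$ be an elliptic curve over a number field $\bbk$. We write $h$ for the absolute logarithmic Weil height, and normalize the canonical height by
\[\hh(p)=\frac12\lim_{k\to\infty}4^{-k}h(x(2^kp)).\]
Then $E(\bbk)\otimes\bbr$ is a Euclidean space with $\|p\|^2=\hh(p)$.

All random variables in this paper take finitely many values. A \emph{conditionally independent copy} of $X$ given $U$ is a random variable $X'$ such that, given any value of $U$, the variables $X$ and $X'$ are independent and identically distributed. If $X$ takes values in a Euclidean space and the vector $m$ is a function of $U$, then
\begin{equation}\label{variance}
\Ex\|X-X'\|^2=2\,\Ex\bigl\|X-\Ex[X\mid U]\bigr\|^2\leq2\,\Ex\|X-m\|^2.
\end{equation}
We write $\mathbf H$ and $\mathbf I$ for Shannon entropy and mutual information, and refer to \cite[Chapter~2]{CT06} for their basic properties.

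\subsection{Directions in the fibres of addition}

The next lemma shows that the representations of a typical sum $a+b$ have a preferred direction. The bound does not involve the dimension.

\begin{lemma}\label{direction}
Let $0<V\leq1$. Let $a,b$ be independent, identically distributed vectors in the unit ball of a Euclidean space, taking at most $n$ values, where $n\geq2$. Put $s=a+b$ and $\zeta=(a-b)/2$, and suppose that $\Ex\|\zeta\|^2\geq V$. Then there are unit vectors $e_s$, indexed by the values of $s$, such that
\[\Ex|\langle\zeta,e_s\rangle|\geq\exp\bigl(-C(V)\sqrt{\log n}\bigr),\]
where $C(V)$ depends only on $V$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the maximum of $\Ex|\langle\zeta,e_s\rangle|$ over all choices of the unit vectors. If a random vector $Y$ satisfies $\|Y\|\leq k$ and is conditionally independent of $\zeta$ given $s$, then
\begin{equation}\label{sigma_bound}
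\Ex|\langle\zeta,Y\rangle|\leq k\sigma.
\end{equation}

Suppose that $k\geq1$ is an integer with $\sigma\leq V^2/(16k^2)$. Take independent copies $(a_i,b_i,s_i,\zeta_i)$ of $(a,b,s,\zeta)$ for $1\leq i\leq k$. Put $\mathbf s=(s_1,\ldots,s_k)$ and $Z=\zeta_1+\cdots+\zeta_k$. Draw $\zeta_1^*$ from the conditional law of $\zeta_1$ given $s_1$, independently of everything else.

We have $\|\zeta_1\|^2\geq V/2$ with probability at least $V/2$. By \eqref{sigma_bound} and Markov's inequality, each of the events
\[|\langle\zeta_1,Z-\zeta_1\rangle|\geq V/4,\qquad|\langle\zeta_1^*,Z\rangle|\geq V/4\]
has probability at most $4k\sigma/V\leq V/(4k)$. Hence
\[\Pr\bigl(\langle\zeta_1,Z\rangle\geq V/4\bigr)\geq V/4,\qquad\Pr\bigl(\langle\zeta_1^*,Z\rangle\geq V/4\bigr)\leq1/k.\]
Now $\mathbf I(\zeta_1;Z\mid\mathbf s)$ is the relative entropy of the law of $(\zeta_1,Z,\mathbf s)$ with respect to that of $(\zeta_1^*,Z,\mathbf s)$. The data processing inequality, applied to the event just considered, gives
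\begin{equation}\label{information_lower}
\mathbf I(\zeta_1;Z\mid\mathbf s)\geq\frac V4\log k-\log2.
\end{equation}

Let $\mathbf H_k$ be the entropy of a sum of $k$ independent copies of $a$. The $\zeta_i$ are conditionally independent given $\mathbf s$, and $Z=\sum a_i-\frac12\sum s_i$. Therefore
\begin{align*}
k\,\mathbf I(\zeta_1;Z\mid\mathbf s)=\sum_{i=1}^k\mathbf I(\zeta_i;Z\mid\mathbf s)&\leq\mathbf H(Z\mid\mathbf s)\\
&\leq\mathbf H\Bigl(\sum a_i\Bigm|\sum a_i+\sum b_i\Bigr)=2\mathbf H_k-\mathbf H_{2k}.
\end{align*}
Together with \eqref{information_lower}, this yields
\[\frac V4\log k-\log2\leq2\Bigl(\frac{\mathbf H_k}{k}-\frac{\mathbf H_{2k}}{2k}\Bigr).\]
If $\sigma\leq4^{-m}V^2/16$, we may add these inequalities for $k=1,2,4,\ldots,2^m$. The right-hand side telescopes, and we obtain
\[(m+1)\Bigl(\frac{Vm}{8}-1\Bigr)\log2\leq2\mathbf H_1\leq2\log n.\]
This is false once $m/\sqrt{\log n}$ exceeds a constant depending on $V$, and the lemma follows.
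\end{proof}

\begin{corollary}\label{upper_bound}
Let $0<\eta\leq1$ and $H>0$. Let $\cP\subseteq E(\bbk)$ be a set of $n\geq2$ points, each satisfying $\eta H\leq\hh(p)\leq H$, and let $(a,b)$ be uniform on $\cP^2$. Then there is a function $\chi:\cP^2\to\{\pm1\}$ with the following property. If a random variable $U$ determines $a+b$ and $\chi(a,b)$, and if $a'$ is a conditionally independent copy of $a$ given $U$, then
\[\Ex\,\hh(a-a')\leq\Ex\,\hh(a)-H\exp\bigl(-C(\eta)\sqrt{\log n}\bigr),\]
where $C(\eta)$ depends only on $\eta$.
\end{corollary}

\begin{proof}
In $E(\bbk)\otimes\bbr$, put $s=a+b$ and $\zeta=(a-b)/2=a-s/2$. Then
\[2\,\Ex\|\zeta\|^2=\Ex\,\hh(a)-\|\Ex a\|^2\leq\Ex\,\hh(a).\]
If $\Ex\|\zeta\|^2\leq\eta H/4$, then \eqref{variance} with $m=s/2$ gives $\Ex\,\hh(a-a')\leq\eta H/2\leq\Ex\,\hh(a)-\eta H/2$, and any $\chi$ will do.

Otherwise, apply Lemma~\ref{direction} with $V=\eta/4$ to the vectors $a/\sqrt H$ and $b/\sqrt H$. We obtain unit vectors $e_s$ such that
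\[\sigma:=\Ex|\langle\zeta,e_s\rangle|\geq\sqrt H\exp\bigl(-C(V)\sqrt{\log n}\bigr).\]
Let $\chi$ be $1$ if $\langle\zeta,e_s\rangle\geq0$ and $-1$ otherwise. By \eqref{variance} with $m=s/2+\sigma\chi e_s$,
\[\Ex\,\hh(a-a')\leq2\,\Ex\|\zeta-\sigma\chi e_s\|^2=2\,\Ex\|\zeta\|^2-2\sigma^2\leq\Ex\,\hh(a)-2\sigma^2.\qedhere\]
\end{proof}

\section{Gap principles}\label{Gap_principles}

This section proves a lower bound that matches Corollary~\ref{upper_bound} to first order. Since the two main terms coincide, we cannot afford to lose even a fixed constant at any place. Every error term will therefore come with a small factor.

\subsection{Weierstrass models and height parameters}\label{models}

Every elliptic curve over $\overline\bbq$ has a model
\begin{equation}\label{model}
E:y^2=f(x)=x^3+Ax+B,\qquad\text{with $A=B$ or $(A,B)\in\{(1,0),(0,1)\}$}.
\end{equation}
Fix such a model over a number field $\bbk$, with discriminant $\Delta$ and $j$-invariant $j$. Put $h_E=1+h(A)+h(B)$. If $A=B$, then $j=6912A/(4A+27)$. Hence $h_E\ll1+h(j)$ in all cases.

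For a place $v$ of $\bbk$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value of $\bbq$. The symbol $\sum_v$ denotes the sum over all places \emph{weighted} by $[\bbk_v:\bbq_v]/[\bbk:\bbq]$. Put $\epsilon_v=1$ if $v$ is archimedean and $\epsilon_v=0$ otherwise, and set
\[J_v=\epsilon_v+\log^+|A|_v+\log^+|B|_v+\bigl|\log|\Delta|_v\bigr|,\qquad\delta_v=\tfrac1{12}\log|\Delta|_v.\]
Then $\sum_vJ_v\ll h_E$ and $\log^+|j|_v\ll J_v$.

We treat Theorems~\ref{main_theorem} and~\ref{main_theorem_product} together, by means of a function $F$ and a point $t\in E(\bbk)$. In the \emph{additive case},
\[F(a,b)=x(a)+x(b),\qquad t=O.\]
In the \emph{multiplicative case}, for a fixed $\tau\in\bbk$,
\[F(a,b)=(x(a)-\tau)(x(b)-\tau),\qquad x(t)=\tau.\]
A non-empty finite set $\cP\subseteq E(\bbk)$ is \emph{admissible} if it avoids $\{O,t,-t\}$ and, in the multiplicative case, satisfies $\cP=-\cP$. For an admissible set of $n$ points, put
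\[\cW=\{F(a,b):a,b\in\cP\},\qquad\Lambda(\cP)=\frac{n^3}{|\cP+\cP|\,|\cW|}.\]
Given $c\in\cP$ and $w\in\cW$, at most two points $d$ satisfy $F(c,d)=w$. In particular, $|\cW|\geq n/2$ and $\Lambda(\cP)\leq2n$.

\subsection{Local height estimates}

Until the end of subsection~\ref{local_gap}, we fix a place $v$ and drop it from the notation. Let $\lambda=\lambda_v$ be the N\'eron function, normalized as in \cite[Chapter~VI]{Sil94}, with $\lambda(O)=+\infty$. It is even, it is unchanged by field extensions and changes of model, and $\hh(p)=\sum_v\lambda_v(p)$ for $p\in E(\bbk)\setminus\{O\}$. Moreover, $\frac12\log|x(p)|-\lambda(p)\to\delta$ as $p\to O$.

If a rational function $\varphi$ has divisor $\sum m_i(p_i)$, then
\begin{equation}\label{divisor}
\log|\varphi(p)|+\sum m_i\lambda(p-p_i)\quad\text{is constant;}
\end{equation}
see \cite[Chapter~11]{Lan83}. In particular, for $p,q\neq O$,
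\begin{equation}\label{parallelogram}
\lambda(p-q)+\lambda(p+q)=-\log|x(p)-x(q)|+2\lambda(p)+2\lambda(q)+2\delta.
\end{equation}

The next lemma collects standard facts, with their dependence on $E$ made explicit.

\begin{lemma}\label{Neron}
The following hold on $E(\bbk_v)$.
\begin{enumerate}
\item $\lambda(p)=\frac12\log^+|x(p)|+O(J)$ for $p\neq O$. In particular, $\lambda\geq-O(J)$.
\item $\lambda(p\pm q)\geq\min\{\lambda(p),\lambda(q)\}-O(J)$.
\item For every $T\geq0$ there is an even, real-valued, positive definite function $\lambda_T$ with
\[\min\{\lambda,T\}\leq\lambda_T\leq\min\{\lambda+\epsilon e^{-T},\,T+O(J)\}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
The two binary quartic forms giving $x(2p)$ have resultant $\Delta^2$. The duplication formula for $\lambda$ therefore shows that the bounded function $u=\lambda-\frac12\log^+|x|$ satisfies $u(2p)-4u(p)=O(J)$. Taking suprema proves (1).

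Suppose that $v$ is finite. After a field extension, $E$ has good or split multiplicative reduction. By \cite[Theorems~VI.4.1 and~VI.4.2]{Sil94},
\[\lambda(p)=i(p)+\tfrac12\mathbf B_2(r(p))\log^+|j|.\]
Here $i\geq0$, the sets $\{i>u\}$ are subgroups for $u\geq0$, the map $r$ is a homomorphism to $\bbr/\bbz$, and $\mathbf B_2$ is the periodic second Bernoulli function. This gives (2). For (3), replace $i$ by $\min\{i,T+\log^+|j|\}$ in this formula. The required inequalities are clear. The truncation of $i$ is an integral of indicator functions of subgroups, and $\mathbf B_2$ has non-negative Fourier coefficients, so the resulting function is positive definite.

Suppose that $v$ is archimedean, so that $J\geq1$. Write $E(\bbc)=\bbc/(\bbz+\bbz\omega)$ with $\omega$ in the standard fundamental domain. Then $\operatorname{Im}\omega\ll J$. The product expansion \cite[Theorem~VI.3.4]{Sil94} gives
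\begin{equation}\label{archimedean_size}
\lambda(z)=\log^+\bigl(1/\operatorname{dist}(z)\bigr)+O(J),
\end{equation}
where $\operatorname{dist}(z)$ is the distance from $z$ to the lattice. This gives (2).

The function $\lambda$ has mean zero, and its Laplacian is the constant $2\pi/\operatorname{Im}\omega$ minus $2\pi$ times the point mass at $0$. Hence its Fourier coefficients are non-negative. Put $\rho=\exp(-T-C_0J)$ with a large absolute constant $C_0$. Let $\lambda_T$ be obtained by convolving $\lambda$ twice with the uniform measure on the circle $|z|=\rho$. This multiplies each Fourier coefficient by the square of a real number, so the continuous function $\lambda_T$ is positive definite.

The function $\lambda(z)-\pi|z|^2/(2\operatorname{Im}\omega)$ is superharmonic on $\bbc$ and harmonic off the lattice. Consequently
\[\lambda_T(z)\leq\lambda(z)+\pi\rho^2/\operatorname{Im}\omega,\]
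with equality if $\operatorname{dist}(z)>2\rho$. If $\operatorname{dist}(z)\leq2\rho$, then \eqref{archimedean_size} and Jensen's formula give $\lambda_T(z)=\log(1/\rho)+O(J)$. Together with \eqref{archimedean_size}, these facts prove (3).
\end{proof}

By part (1), $\hh(p)=\frac12h(x(p))+O(h_E)$ for $p\neq O$. We shall mostly use positive definiteness in the following form. If $p,q$ are independent random points, and $p',q'$ are independent copies of them, then
\begin{equation}\label{positivity}
2\,\Ex\lambda_T(p-q)\leq\Ex\lambda_T(p-p')+\Ex\lambda_T(q-q').
\end{equation}

We need a similar inequality on the projective line. Put $[z]=(1+|z|^2)^{1/2}$ if $v$ is archimedean and $[z]=\max\{1,|z|\}$ otherwise, and define
\[\kappa(z,z')=-\log\frac{|z-z'|}{[z][z']}\in[0,+\infty].\]

\begin{lemma}\label{line}
Let $z,z'$ be independent, identically distributed elements of $\bbk_v$, and let $T\geq0$. Then
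\[\Ex\min\{\kappa(z,-z'),T\}\leq\Ex\min\{\kappa(z,z'),2T\}+\epsilon e^{-2T}.\]
\end{lemma}

\begin{proof}
If $v$ is finite, put $\tilde\kappa=\min\{\kappa,T\}$. The relations $\kappa(z,z')>u$ are equivalence relations, so $\tilde\kappa$ is a positive semidefinite kernel.

If $v$ is archimedean, put $\tilde\kappa=-\frac12\log(e^{-2\kappa}+e^{-4T})$. Here $e^{-\kappa}$ is the Euclidean distance on a sphere in $\bbr^3$. Gaussian kernels are positive semidefinite, and $-\log y=\int_0^\infty(e^{-uy}-e^{-u})\,du/u$. Hence $\tilde\kappa$ is positive semidefinite on signed measures of total mass zero.

In both cases $\tilde\kappa(-z,-z')=\tilde\kappa(z,z')$ and
\[\min\{\kappa,T\}-\epsilon e^{-2T}\leq\tilde\kappa\leq\min\{\kappa,2T\}.\]
Applying positivity to the difference of the laws of $z$ and $-z$ gives $\Ex\tilde\kappa(z,-z')\leq\Ex\tilde\kappa(z,z')$, and the lemma follows.
\end{proof}

\subsection{Chords through a fixed point}

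We abbreviate $x(p),y(p)$ to $x_p,y_p$. Fix $s\neq O$. For $a\notin\{O,s\}$, put $b=s-a$ and let $\ell=\ell(a)$ be the slope of the line that meets $E$ in $a$, $b$, and $-s$. Then
\begin{equation}\label{cubic}
f(X)-\bigl(\ell(X-x_s)-y_s\bigr)^2=(X-x_a)(X-x_b)(X-x_s).
\end{equation}
Dividing by $X-x_s$ and comparing coefficients, we find
\begin{equation}\label{symmetric}
x_a+x_b=\ell^2-x_s,\qquad x_ax_b=x_s\ell^2+2y_s\ell+x_s^2+A.
\end{equation}

\begin{lemma}\label{slope}
Let $a+b=a'+b'=s$, where none of these five points is $O$. Then
\[\lambda(a-a')+\lambda(a-b')=-\log|\ell(a)-\ell(a')|+\lambda(a)+\lambda(b)+\lambda(a')+\lambda(b')-\lambda(s)+\delta.\]
\end{lemma}

\begin{proof}
As a function of $a$, the slope $\ell(a)=(y_a+y_s)/(x_a-x_s)$ has polar divisor $(O)+(s)$. Thus $\ell(a)-\ell(a')$ has divisor $(a')+(b')-(O)-(s)$. By \eqref{divisor}, the two sides differ by a quantity independent of $a$. As $a\to O$, we have $\ell(a)^2/x_a\to1$, so that $\log|\ell(a)-\ell(a')|-\lambda(a)\to\delta$. Both sides then tend to $\lambda(a')+\lambda(b')$.
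\end{proof}

\subsection{The local gap principle}\label{local_gap}

Fix $s,c\in E(\bbk)\setminus\{O,\pm t\}$. When $a+b=s$, the equation $F(a,b)=F(c,d)$ can be written as
\begin{equation}\label{quadratic}
x_d=\alpha z^2+\gamma,\qquad z=\ell(a)+\beta.
\end{equation}
In the additive case this follows from \eqref{symmetric}, with $(\alpha,\beta,\gamma)=(1,0,-x_s-x_c)$. In the multiplicative case it follows by putting $X=\tau$ in \eqref{cubic}, with
\[\alpha=\frac{x_s-\tau}{x_c-\tau},\qquad\beta=\frac{y_s}{x_s-\tau},\qquad\gamma=\tau-\frac{f(\tau)}{(x_s-\tau)(x_c-\tau)}.\]
Define
\[N=N_v(s,c)=J+\log^+|x_s|+\bigl|\log|\alpha|\bigr|+\log^+|\beta|+\log^+|\gamma|.\]
For a function $u$ on $E(\bbk)$, write $u^t(p)=\frac12(u(p+t)+u(p-t))$. Finally, put
\[g=\lambda+\lambda^t,\qquad k_T(p,q)=\tfrac12\bigl(\lambda_T(p-q)+\lambda_T(p+q)\bigr).\]

\begin{theorem}\label{local_gap_principle}
There is an absolute constant $C_1>0$ with the following property. Let $s,c$ be as above, and let $(a,b,d)$ be a random triple of points of $E(\bbk)\setminus\{O,\pm t\}$ such that $a+b=s$ and $F(a,b)=F(c,d)$. Let $(a',b',d')$ be an independent copy. Then, for every $T\geq0$,
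\begin{multline*}
2\,\Ex\min\{\lambda(a-a'),4T+C_1N\}\\
\geq\Ex k_T(d,d')+\Ex\bigl(g(a)+g(b)-g(d)\bigr)-\lambda^t(s)-O(\epsilon e^{-T}).
\end{multline*}
\end{theorem}

\begin{proof}
With $z$ as in \eqref{quadratic}, put
\begin{align*}
\phi&=\lambda(a)+\lambda(b)-\log[z]-\tfrac12\lambda(s)+\tfrac12\delta,\\
\psi&=2\lambda(d)-2\log[z]-\tfrac12\log|\alpha|+\delta,
\end{align*}
and define $z',\phi',\psi'$ in the same way from the copy. Lemma~\ref{slope} gives
\begin{equation}\label{first_cover}
\lambda(a-a')+\lambda(a-b')=\kappa(z,z')+\phi+\phi'.
\end{equation}
Since $x_d-x_{d'}=\alpha(z-z')(z+z')$, the identity \eqref{parallelogram} gives
\begin{equation}\label{second_cover}
\lambda(d-d')+\lambda(d+d')=\kappa(z,z')+\kappa(z,-z')+\psi+\psi'.
\end{equation}

By \eqref{symmetric},
\[\log^+|x_a|+\log^+|x_b|=\log\max\{1,|x_a+x_b|,|x_ax_b|\}+O(\epsilon)=2\log[z]+O(N).\]
By \eqref{quadratic}, $\log^+|x_d|=2\log[z]+O(N)$. Lemma~\ref{Neron}(1) now shows that $\phi$ and $\psi$ are $O(N)$. These bounds will be used only to adjust levels of truncation.

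Take $T_1=2T+O(N)$, with a sufficiently large constant. Since $\kappa\geq0$, Lemma~\ref{Neron}(3) and \eqref{second_cover} imply
\[2k_T(d,d')\leq\min\{\kappa(z,z'),T_1\}+\min\{\kappa(z,-z'),T_1\}+\psi+\psi'+2\epsilon e^{-T}.\]
Taking expectations and applying Lemma~\ref{line}, we obtain
\begin{equation}\label{step_one}
\Ex k_T(d,d')\leq\Ex\min\{\kappa(z,z'),2T_1\}+\Ex\psi+O(\epsilon e^{-T}).
\end{equation}

Next take $T_2=2T_1+O(N)$, again with a sufficiently large constant. Since $\lambda\geq-O(J)$, the identity \eqref{first_cover} implies
\begin{align*}
\min\{\kappa(z,z'),2T_1\}+\phi+\phi'&\leq\min\{\lambda(a-a'),T_2\}+\min\{\lambda(a-b'),T_2\}\\
&\leq\lambda_{T_2}(a-a')+\lambda_{T_2}(a-b').
\end{align*}
As $b-b'=a'-a$, the inequality \eqref{positivity} gives $\Ex\lambda_{T_2}(a-b')\leq\Ex\lambda_{T_2}(a-a')$. By Lemma~\ref{Neron}(3), it follows that
\begin{equation}\label{step_two}
\Ex\min\{\kappa(z,z'),2T_1\}+2\,\Ex\phi\leq2\,\Ex\min\{\lambda(a-a'),4T+C_1N\}+O(\epsilon e^{-T})
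\end{equation}
for a suitable $C_1$.

In view of \eqref{step_one} and \eqref{step_two}, it remains to show that
\begin{equation}\label{unary}
2\phi-\psi=g(a)+g(b)-g(d)-\lambda^t(s).
\end{equation}
By definition,
\[2\phi-\psi=2\lambda(a)+2\lambda(b)-2\lambda(d)-\lambda(s)+\tfrac12\log|\alpha|.\]
In the additive case $\alpha=1$ and $\lambda^t=\lambda$, so \eqref{unary} holds. In the multiplicative case, the equation $F(a,b)=F(c,d)$ and the identity \eqref{parallelogram} give
\[\alpha=\frac{(x_s-\tau)(x_d-\tau)}{(x_a-\tau)(x_b-\tau)},\qquad\tfrac12\log|x_p-\tau|=\lambda(p)-\lambda^t(p)+\lambda(t)+\delta.\]
Substituting the second formula for $p=s,d,a,b$ yields \eqref{unary}.
\end{proof}

\subsection{The global gap principle}

Summing Theorem~\ref{local_gap_principle} over all places as it stands would lose the whole main term, because of the term $-\lambda^t_v(s)$. We therefore apply it only where $s$ is not exceptionally close to $\pm t$. What remains of that term is absorbed by $k_T$.

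\begin{theorem}\label{global_gap_principle}
Let $\cP$ be an admissible set of $n\geq2$ points, and let $\chi:\cP^2\to\{\pm1\}$ be any function. Let $H$ be an upper bound for $h_E$, for $\hh(t)$, and for the canonical heights of the points of $\cP$. Choose $(a,b)$ uniformly from $\cP^2$, and then choose $(c,d)$ uniformly from the pairs in $\cP^2$ with $F(c,d)=F(a,b)$. Let $a'$ be a conditionally independent copy of $a$ given
\[U=(a+b,\,c,\,\chi(a,b)).\]
Then
\[\Ex\,\hh(a-a')\geq\Ex\,\hh(a)-O\bigl(H\Lambda(\cP)^{-1/9}\bigr).\]
\end{theorem}

\begin{proof}
Put $s=a+b$, $\Lambda=\Lambda(\cP)$, and $R=\Lambda^{2/9}$. We may assume that $R$ exceeds a large absolute constant, since otherwise the assertion is trivial. As $\Lambda\leq2n$, we have $R^2\leq n$. The pair $(c,d)$ is uniform on $\cP^2$, so each of $a,b,d$ has the uniform law $\mu$ on $\cP$. Extend $a'$ to a conditionally independent copy $(a',b',d')$ of $(a,b,d)$ given $U$.

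\medskip
\noindent\emph{Step 1: the probability that $a=a'$.}
Put $L=\Lambda^{1/3}$, and let $r(w)$ be the number of pairs in $\cP^2$ at which $F$ equals $w$. Outside an event of probability at most $1/L$, we have $r(F(a,b))\geq n^2/(L|\cW|)$. In that case the observed value of $(a,b,c)$ has probability at most $2L|\cW|/n^4$.

The variable $U$ takes at most $2n|\cP+\cP|$ values. Outside another event of probability at most $1/L$, its observed value therefore has probability at least $(2Ln|\cP+\cP|)^{-1}$.

Since $(a,U)$ and $(a,b,c)$ determine each other, outside these two events the observed value of $a$ has conditional probability at most $4L^2/\Lambda$ given $U$. Hence
\begin{equation}\label{collision}
\Pr(a=a')\leq6\Lambda^{-1/3}=6R^{-3/2}.
\end{equation}

\medskip
\noindent\emph{Step 2: the levels of truncation.}
Put $\lambda_v^\circ(p)=\max\{\lambda_v(p),0\}$ for $p\neq O$, and $\lambda_v^\circ(O)=0$. By Lemma~\ref{Neron}(1), $\sum_v\lambda_v^\circ(p)\leq\hh(p)+O(h_E)$. Define
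\begin{gather*}
M_v=J_v+\Ex\lambda_v^\circ(a-b)+\sum_{i=-2}^{2}\bigl(\Ex\lambda_v^\circ(a+it)+\Ex\lambda_v^\circ(s+it)\bigr),\\
T_v=RM_v,\qquad G_v=J_v+\sum_{i=-1}^{1}\bigl(\lambda_v^\circ(a+it)+\lambda_v^\circ(b+it)\bigr).
\end{gather*}
Let $\cD$ be the event $s\in\{O,\pm t\}$. Let $\cB_v$ be the event that $\cD$ fails and $\lambda_v(s+t)>T_v$ or $\lambda_v(s-t)>T_v$. Both events are determined by $U$, and
\[\Pr(\cD)\leq3/n,\qquad\Pr(\cB_v)\leq2/R.\]
The second bound is Markov's inequality; if $M_v=0$, then $\cB_v$ is empty.

Put $N_v=N_v(s,c)$ off $\cD$, and $N_v=0$ on $\cD$. The numbers $x_s,\alpha,\beta,\gamma$ have height $O(H)$. Thus, for every outcome,
\begin{equation}\label{total_size}
\sum_v(M_v+G_v+N_v)\ll H.
\end{equation}
Define
\[X_v=\min\{\lambda_v(a-a'),4T_v+C_1N_v\}.\]
Then $\sum_vX_v\leq\hh(a-a')$ if $a\neq a'$, and $\sum_vX_v\ll RH$ if $a=a'$. By \eqref{collision},
\begin{equation}\label{sum_upper}
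\sum_v\Ex X_v\leq\Ex\,\hh(a-a')+O(HR^{-1/2}).
\end{equation}

\medskip
\noindent\emph{Step 3: an inequality for every value of $U$.}
Fix $v$, write $T=T_v$, and let $\lambda_T$, $k_T$, and $g$ refer to this place. For a finitely supported signed measure $\nu$, put $Q(\nu)=\iint k_T\,d\nu\,d\nu$. This is the energy of the even part of $\nu$ for the kernel $\lambda_T(p-q)$, so $Q$ is a positive semidefinite quadratic form.

Let $\mu_U$ be the conditional law of $d$ given $U$. Put $\theta=1/2$ on $\cB_v$ and $\theta=1$ elsewhere, and let
\[Y_v=\epsilon_ve^{-T}+\one_{\cB_v}G_v+\one_{\cD}(T+G_v).\]
We claim that
\begin{equation}\label{all_U}
2\,\Ex[X_v\mid U]\geq\theta Q(\mu_U)-\lambda_T^t(s)+\Ex[g(a)+g(b)-g(d)\mid U]-O\bigl(\Ex[Y_v\mid U]\bigr).
\end{equation}

Off $\cB_v\cup\cD$ we have $\lambda_v(s\pm t)\leq T$, so that $\lambda_v^t(s)\leq\lambda_T^t(s)$. There \eqref{all_U} follows from Theorem~\ref{local_gap_principle}. On $\cB_v\cup\cD$ we use the bounds
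\[X_v\geq-O(J_v),\qquad g(a)+g(b)-g(d)\leq O(G_v),\qquad Q(\mu_U)\leq T+O(J_v).\]
Together with $\lambda_T\geq-O(J_v)$, they prove \eqref{all_U} on $\cD$. On $\cB_v$, one of the numbers $\lambda_T(s\pm t)$ is at least $T$. Thus $\lambda_T^t(s)\geq T/2-O(J_v)\geq\theta Q(\mu_U)-O(J_v)$, and \eqref{all_U} holds there as well.

\medskip
\noindent\emph{Step 4: the main terms.}
Since $\mu=\Ex\mu_U$, the triangle and Cauchy-Schwarz inequalities give
\[Q(\mu)\leq\bigl(\Ex\,Q(\mu_U)^{1/2}\bigr)^2\leq\Ex[\theta^{-1}]\,\Ex[\theta Q(\mu_U)]\leq(1+2/R)\,\Ex[\theta Q(\mu_U)].\]
Each of $a\pm b$ equals $O$ with probability at most $1/n$. Hence
\[Q(\mu)=\tfrac12\Ex\lambda_T(a-b)+\tfrac12\Ex\lambda_T(a+b)\ll M_v+T/n\ll M_v,\]
and so $\Ex[\theta Q(\mu_U)]\geq Q(\mu)-O(M_v/R)$.

By \eqref{positivity} with $p=a$ and $q=-b\mp t$, we have $\Ex\lambda_T(s\pm t)\leq\Ex\lambda_T(a-b)$. In the additive case $t=O$, and it follows that
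\[\Ex\lambda_T^t(s)\leq Q(\mu).\]
The same inequality holds in the multiplicative case, because $\cP=-\cP$ implies $Q(\mu)=\Ex\lambda_T(a-b)$. Averaging \eqref{all_U} therefore gives
\begin{equation}\label{averaged}
2\,\Ex X_v\geq\Ex\,g(a)-O\bigl(M_v/R+\Ex Y_v\bigr).
\end{equation}

\medskip
\noindent\emph{Step 5: the error terms.}
We show that
\begin{equation}\label{rare}
\Ex[\one_{\cB_v}G_v]\ll M_vR^{-1/2}.
\end{equation}
We may assume that $M_v>0$. The term $J_v$ contributes at most $2M_v/R$. By the symmetry between $a$ and $b$, it is enough to treat $\lambda_v^\circ(a+it)$ for $|i|\leq1$. The outcomes with $\lambda_v^\circ(a+it)\leq R^{1/2}M_v$ contribute at most $2M_vR^{-1/2}$. For any other outcome in $\cB_v$, we apply Lemma~\ref{Neron}(2) to the difference of $s\pm t$ and $a+it$. Since $R$ is large and $J_v\leq M_v$, this gives
\[\max_{|i'|\leq2}\lambda_v(b+i't)\geq\tfrac12R^{1/2}M_v.\]
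This event depends only on $b$, and has probability at most $2R^{-1/2}+5/n$. Since $a$ and $b$ are independent and $\Ex\lambda_v^\circ(a+it)\leq M_v$, we obtain \eqref{rare}.

At an archimedean place $M_v\geq1$, so $\epsilon_ve^{-T_v}\leq M_v/R$ for all $v$. By \eqref{total_size} and \eqref{rare},
\[\sum_v\Ex Y_v\ll HR^{-1/2}+RH/n\ll HR^{-1/2}.\]
Finally, $\sum_vg(a)=2\hh(a)+\hh(t)\geq2\hh(a)$. Summing \eqref{averaged} over $v$ and using \eqref{sum_upper} proves the theorem, as $R^{-1/2}=\Lambda^{-1/9}$.
\end{proof}

\section{An extraction lemma}\label{Extraction}

To compare Corollary~\ref{upper_bound} with Theorem~\ref{global_gap_principle}, we need the heights of the points to be comparable to one another, and not much smaller than $h_E$ or $\hh(t)$. In this section we show that at least half of the points have this property when $\Lambda(\cP)$ is large. We keep the notation of subsection~\ref{models}.

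\begin{theorem}[Gao-Ge-K\"uhne]\label{Bogomolov}
There are absolute constants $c_2,C_2>0$ with the following property. Let $X\subseteq E\times E$ be an irreducible curve over $\overline\bbq$ of degree at most $4$ with respect to the divisor $\{O\}\times E+E\times\{O\}$. If $X$ is not a translate of an elliptic subcurve, then at most $C_2$ points $(p,q)\in X(\overline\bbq)$ satisfy $\hh(p)+\hh(q)\leq c_2h_E$.
\end{theorem}

\begin{proof}
Such a curve generates $E\times E$ and contains no coset of positive dimension. The statement is then a special case of the New Gap Principle \cite[Theorem~1.2]{GGK21}. That theorem is phrased in terms of the stable Faltings height, and $h_E\ll1+h(j)\ll\max\{1,h_{\mathrm{Fal}}(E\times E)\}$ by \cite{Sil86}.
\end{proof}

\begin{lemma}\label{extraction_lemma}
There are absolute constants $\Lambda_0\geq8$ and $0<\eta\leq1$ with the following property. Let $\cP$ be an admissible set of $n$ points with $\Lambda(\cP)\geq\Lambda_0$. Then there are an admissible subset $\cP'\subseteq\cP$ with $|\cP'|\geq n/2$ and a number $H\geq\max\{h_E,\hh(t)\}$ such that
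\[\eta H\leq\hh(p)\leq H\quad\text{for all }p\in\cP'.\]
\end{lemma}

\begin{proof}
The hypothesis gives $n\geq\Lambda_0/2$ and $|\cW|\leq n^2/\Lambda_0$. Let $h_0$ be the least number for which
\[\cP_0=\{p\in\cP:\hh(p)\leq h_0\}\]
has at least $n/4$ elements. Fewer than $n/4$ points of $\cP$ have height less than $h_0$.

\medskip
\noindent\emph{Step 1: $h_E\ll h_0$.}
For $w\in\cW$, the zero divisor $X_w$ of $F-w$ on $E\times E$ has degree $4$. In the multiplicative case $w\neq0$, so in both cases each component of $X_w$ dominates both factors. On $X_w$ we have $x_q=\iota_w(x_p)$, where $\iota_w$ is the M\"obius transformation $X\mapsto w-X$ or $X\mapsto\tau+w/(X-\tau)$.

Suppose that a component of $X_w$ is a translate of an elliptic subcurve. Its two projections to $E$ are then unramified. Hence the functions $x_p$ and $x_q$ on this component have the same branch locus, consisting of $\infty$ and the roots of $f$. So $\iota_w$ preserves this set. Fix a root $e$ of $f$, with $e\neq\tau$ in the multiplicative case. The value $\iota_w(e)$ is finite and determines $w$. Thus such a component exists for at most three values of $w$, and these account for at most $6n$ pairs in $\cP^2$.

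If $2h_0\leq c_2h_E$, we apply Theorem~\ref{Bogomolov} to the components of $X_w$ for all other $w$, and find
\[n^2/16\leq|\cP_0|^2\leq6n+4C_2|\cW|.\]
This is impossible when $\Lambda_0$ is large.

\medskip
\noindent\emph{Step 2: $\hh(t)\ll h_0$.}
Only the multiplicative case needs an argument. We have $|x(\cP_0)|\geq n/8$. When $\Lambda_0$ is large, there are therefore two different unordered pairs $\{x_1,x_2\}$ and $\{x_3,x_4\}$ in $x(\cP_0)$ with $(x_1-\tau)(x_2-\tau)=(x_3-\tau)(x_4-\tau)$. That is,
\[\tau(x_1+x_2-x_3-x_4)=x_1x_2-x_3x_4.\]
The coefficient of $\tau$ is non-zero, since otherwise the two pairs would have the same sum and the same product. Hence $h(\tau)\ll h_0+h_E\ll h_0$, and so $\hh(t)\ll h_0$.

\medskip
\noindent\emph{Step 3: few points have height much larger than $h_0$.}
Let $\cP_1=\{p\in\cP:\hh(p)>C_3h_0\}$, where $C_3$ is a large absolute constant. We claim that the map
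\[\cP_1\times\cP_0\times\cP_0\longrightarrow(\cP+\cP)\times\cW,\qquad(a,b,c)\longmapsto(a+b,F(a,c))\]
is at most two-to-one. It suffices to show that two triples $(a,b,c)$ and $(a',b',c')$ with the same image have $a=a'$.

Suppose otherwise. Then $s=a'-a=b-b'$ is a non-zero point with $\hh(s)\leq4h_0$. The equation $F(a,c)=F(a',c')$ has the form $x_{a'}=\xi x_a+\xi'$, where $\xi\neq0$ and both $\xi$ and $\xi'$ have height $O(h_0)$. Expanding $(x_{a'}-\xi x_a-\xi')(x_a-\xi x_{a'}-\xi')=0$, we get
\[(1+\xi)^2x_ax_{a'}-\xi(x_a+x_{a'})^2-\xi'(1-\xi)(x_a+x_{a'})+(\xi')^2=0.\]
Now apply \eqref{symmetric} to the points $a'$ and $-a$, whose sum is $s$. Their slope $\ell$ is a root of a quartic polynomial with leading coefficient $-\xi$, all of whose coefficients have height $O(h_0)$. Hence $h(\ell)\ll h_0$, and \eqref{symmetric} gives $\hh(a)\ll h_0$. This contradicts $a\in\cP_1$ when $C_3$ is large, and the claim follows.

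Consequently $|\cP_1|(n/4)^2\leq2n^3/\Lambda_0$, so $|\cP_1|\leq n/4$ if $\Lambda_0\geq128$. The set
\[\cP'=\{p\in\cP:h_0\leq\hh(p)\leq C_3h_0\}\]
has at least $n/2$ elements, and it is admissible because $\hh$ is even. By Steps 1 and 2, we may take $H$ to be a large absolute multiple of $h_0$.
\end{proof}

\section{Proof of Theorems~\ref{main_theorem} and~\ref{main_theorem_product}}\label{Proof}

\subsection*{Reduction to number fields}

A change of Weierstrass equation acts on $x$ by an affine map. We may therefore assume that $E$ is given by $y^2=x^3+Ax+B$, at the cost of replacing $x(a)x(b)$ by $(x(a)-\tau)(x(b)-\tau)$ for some $\tau\in\bbc$. In the additive case put $\tau=0$.

Let $\mathcal R\subseteq\bbc$ be the $\bbq$-algebra generated by $A$, $B$, $\Delta^{-1}$, $\tau$, the coordinates of the points of $\cP$, and the inverses of all non-zero differences of these coordinates. By the Nullstellensatz, there is a homomorphism $\mathcal R\to\overline\bbq$. The curve $E$ extends to an elliptic curve over $\mathcal R$, so specialization is a group homomorphism on $E(\mathcal R)$. It is injective on $\cP$, sends no point of $\cP$ to $O$, and is compatible with $F$. Thus it preserves $n$ and the condition $\cP=-\cP$, and it increases neither $|\cP+\cP|$ nor $|\cW|$.

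After rescaling $x$ and $y$, we may assume that $E$ has the form \eqref{model}, and that $E$, $\cP$, and $t$ are defined over a number field $\bbk$. By enlarging $C$, we may also assume that $n$ is large. Removing $\pm t$ from $\cP$ then decreases the ratio $n^3/(|\cP+\cP|\,|\cW|)$ by at most a factor of $2$. It is therefore enough to prove that
\begin{equation}\label{goal}
\log\Lambda(\cP)\leq O\bigl(\sqrt{\log n}\bigr)
\end{equation}
for every admissible set $\cP$ of $n\geq2$ points.

\subsection*{Comparison of the two bounds}

We may assume that $\Lambda(\cP)\geq\Lambda_0$, so that $n\geq4$. Let $\cP'$ and $H$ be given by Lemma~\ref{extraction_lemma}. Then $|\cP'|\geq2$ and $\Lambda(\cP')\geq\Lambda(\cP)/8$. Let $\chi$ be the function that Corollary~\ref{upper_bound} attaches to $\cP'$. Construct $a$, $U$, and $a'$ from $\cP'$ and $\chi$ as in Theorem~\ref{global_gap_principle}. The two results give
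\[\Ex\,\hh(a)-O\bigl(H\Lambda(\cP)^{-1/9}\bigr)\leq\Ex\,\hh(a-a')\leq\Ex\,\hh(a)-H\exp\bigl(-C(\eta)\sqrt{\log n}\bigr).\]
Hence $\Lambda(\cP)\ll\exp\bigl(9C(\eta)\sqrt{\log n}\bigr)$. Since $\eta$ is absolute, this proves \eqref{goal}, and with it both theorems. \qed

\section{Applications}\label{Applications}

In this section $E/\bbc$ is an elliptic curve, $\cP\subseteq E(\bbc)\setminus\{O\}$ is a set of $n\geq2$ points, and $S=x(\cP)$. The constant $C$ is that of Theorem~\ref{main_theorem}.

\subsection{The admissible exponents}

Theorem~\ref{main_theorem} decides every inequality for a product of powers of the two sumsets.

\begin{corollary}\label{all_exponents}
Fix $E$, and let $u,w\geq0$ and $e$ be real numbers. The inequality
\[|\cP+\cP|^u\,|S+S|^w\geq n^{e-o(1)}\]
holds for all $\cP$ if and only if $e\leq u+w+\min\{u,w\}$. The same is true with $S\cdot S$ in place of $S+S$, for sets with $\cP=-\cP$.
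\end{corollary}

\begin{proof}
For sufficiency, raise the inequality of Theorem~\ref{main_theorem} or~\ref{main_theorem_product} to the power $\min\{u,w\}$, and use the fact that each of the two sets has $\gg n$ elements.

For necessity, first take $\cP=\{\pm p,\ldots,\pm kp\}$ with $p$ of infinite order. This gives $e\leq u+2w$. Then take $\cP$ to be the preimage under $x$ of $\{1,\ldots,k\}$, or of $\{2,4,\ldots,2^k\}$ in the case of products. This gives $e\leq2u+w$.
\end{proof}

\subsection{Generalized arithmetic progressions}

For the configurations of \cite{Cho25}, we obtain a conclusion that is explicit in the dimension and the density, and that is symmetric in the two groups.

\begin{corollary}\label{progressions}
Let $d\geq1$ and $0<\rho\leq1$. If $S$ is a subset of density at least $\rho$ of a proper $d$-dimensional generalized arithmetic progression in $\bbc$, then
\[|\cP+\cP|\geq2^{-d}\rho\,n^2\exp\bigl(-C\sqrt{\log n}\bigr).\]
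If instead $\cP$ is a subset of density at least $\rho$ of such a progression in $E(\bbc)$, then the same lower bound holds for $|S+S|$.
\end{corollary}

\begin{proof}
In either case the progression $G$ satisfies $|G+G|\leq2^d|G|\leq2^dn/\rho$. Now apply Theorem~\ref{main_theorem}.
\end{proof}

\subsection{Large additive energy}

Many additive relations among the $x$-coordinates already force the sumset on the curve to be large.

\begin{corollary}\label{energy}
Let $K\geq2$, and suppose that the equation $x_1+x_2=x_3+x_4$ has at least $|S|^3/K$ solutions in $S$. Then
\[|\cP+\cP|\geq K^{-O(1)}n^2\exp\bigl(-C\sqrt{\log n}\bigr).\]
\end{corollary}

\begin{proof}
The Balog-Szemer\'edi-Gowers theorem \cite[Theorem~2.31]{TV06} provides $S'\subseteq S$ with $|S'|\geq K^{-O(1)}|S|$ and $|S'+S'|\leq K^{O(1)}|S|$. If $|S'|=1$, then $n\leq K^{O(1)}$ and there is nothing to prove. Otherwise, apply Theorem~\ref{main_theorem} to the points of $\cP$ whose $x$-coordinates lie in $S'$.
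\end{proof}

\begin{thebibliography}{HMS26}

\bibitem[BP05]{BP05} M.~Baker and C.~Petsche, \emph{Global discrepancy and small points on elliptic curves}, Int. Math. Res. Not. (2005), no.~61, 3791--3834.

\bibitem[BB21]{BB21} M.~Bays and E.~Breuillard, \emph{Projective geometries arising from Elekes-Szab\'o problems}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{54} (2021), 627--681.

\bibitem[Bre99]{Bre99} A.~Bremner, \emph{On arithmetic progressions on elliptic curves}, Experiment. Math. \textbf{8} (1999), 409--413.

\bibitem[CPS24]{CPS24} A.~Chernikov, Y.~Peterzil, and S.~Starchenko, \emph{Model-theoretic Elekes-Szab\'o for stable and o-minimal hypergraphs}, Duke Math. J. \textbf{173} (2024).

\bibitem[Cho25]{Cho25} S.~Choi, \emph{Additive rigidity for $x$-coordinates of rational points on elliptic curves}, arXiv:2510.03828.

\bibitem[Cho26]{Cho26} S.~Choi, \emph{Additive rigidity for images of rational points on abelian varieties I, II}, arXiv:2603.24340 and arXiv:2606.01299.

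\bibitem[CT06]{CT06} T.~M.~Cover and J.~A.~Thomas, \emph{Elements of Information Theory}, 2nd ed., Wiley, 2006.

\bibitem[Ele97]{Ele97} G.~Elekes, \emph{On the number of sums and products}, Acta Arith. \textbf{81} (1997), 365--367.

\bibitem[ES83]{ES83} P.~Erd\H{o}s and E.~Szemer\'edi, \emph{On sums and products of integers}, in Studies in Pure Mathematics, Birkh\"auser, 1983, 213--218.

\bibitem[GGK21]{GGK21} Z.~Gao, T.~Ge, and L.~K\"uhne, \emph{The uniform Mordell-Lang conjecture}, arXiv:2105.15085.

\bibitem[GP21]{GP21} N.~Garc\'ia-Fritz and H.~Past\'en, \emph{Elliptic curves with long arithmetic progressions have large rank}, Int. Math. Res. Not. (2021), no.~10, 7394--7432.

\bibitem[GP26]{GP26} N.~Garc\'ia-Fritz and H.~Past\'en, \emph{A note on Bremner's conjecture and uniformity}, arXiv:2604.04850.

\bibitem[HMS26]{HMS26} J.~Harrison, A.~Mudgal, and H.~Schmidt, \emph{Uniform sum-product phenomenon for algebraic groups and Bremner's conjecture}, arXiv:2603.06483.

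\bibitem[HV06]{HV06} H.~A.~Helfgott and A.~Venkatesh, \emph{Integral points on elliptic curves and $3$-torsion in class groups}, J. Amer. Math. Soc. \textbf{19} (2006), 527--550.

\bibitem[HS88]{HS88} M.~Hindry and J.~H.~Silverman, \emph{The canonical height and integral points on elliptic curves}, Invent. Math. \textbf{93} (1988), 419--450.

\bibitem[Lan83]{Lan83} S.~Lang, \emph{Fundamentals of Diophantine Geometry}, Springer, 1983.

\bibitem[Lan88]{Lan88} S.~Lang, \emph{Introduction to Arakelov Theory}, Springer, 1988.

\bibitem[Mum65]{Mum65} D.~Mumford, \emph{A remark on Mordell's conjecture}, Amer. J. Math. \textbf{87} (1965), 1007--1016.

\bibitem[Sil86]{Sil86} J.~H.~Silverman, \emph{Heights and elliptic curves}, in Arithmetic Geometry, Springer, 1986, 253--265.

\bibitem[Sil94]{Sil94} J.~H.~Silverman, \emph{Advanced Topics in the Arithmetic of Elliptic Curves}, Grad. Texts in Math. 151, Springer, 1994.

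\bibitem[Tao10]{Tao10} T.~Tao, \emph{Sumset and inverse sumset theory for Shannon entropy}, Combin. Probab. Comput. \textbf{19} (2010), 603--639.

\bibitem[TV06]{TV06} T.~Tao and V.~Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
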